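\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title{A variational selection principle for gradient flows without hidden energy: anisotropic curvature flow and flame propagation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that anisotropic mean curvature flow has a global BV solution from every bounded set of finite perimeter, in every dimension, without the customary assumption of energy convergence. The surface tension may be nonsmooth, so that Wulff shapes with facets are allowed, provided that its unit ball is strictly convex. If it is also differentiable, the solution is a unit-density Brakke flow. For general convex tensions, crystalline ones included, we obtain solutions up to infinitesimal corrugations which carry no extra energy.

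The proof rests on the lattice inequality for Weighted-Energy-Dissipation (WED) functionals. From this inequality we derive an abstract principle: an order-preserving approximation of a gradient flow can be corrected by jumps of vanishing total cost so that its energy converges at every time. A second application concerns the free boundary problem of flame propagation.
\end{abstract}

\noindent\textbf{AMS (MOS) subject classification:} 53E10, 49Q20, 35B51, 35R35.

\section{Introduction}

This paper deals with the existence of global weak solutions to the anisotropic mean curvature flow
\begin{equation}\label{flow}
V=-m(\nu)\,\kappa_\varphi\quad\text{on }\partial E_t
\end{equation}
from a prescribed set $E_0\subset\R^d$. Here $\nu$ is the outer normal, $V$ is the normal velocity, $m$ is the mobility, and $\kappa_\varphi$ is the first variation of the surface energy
\[
P_\varphi(E)=\int_{\partial^*E}\varphi(\nu)\dd\Ha^{d-1}.
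\]

A \emph{BV solution} is a family of sets of finite perimeter whose reduced boundaries satisfy (\ref{flow}) in the sense of distributions. The notion is due to Luckhaus and Sturzenhecker \cite{LS}. They constructed such solutions for the Euclidean perimeter by the time discretization also introduced in \cite{ATW}, under the \emph{assumption} that the perimeters of the approximate solutions converge to the perimeter of the limit. The difficulty is that two sheets of the approximate boundary may collapse onto each other. They then disappear from the limit set, but their energy remains in the limit equation. The anisotropic existence theorems for BV solutions in \cite{CDM,LSU} carry the same assumption. It has been verified for outward minimizing sets \cite{DL,CN}.

Other results restrict the datum or weaken the conclusion. For the Euclidean flow and its weighted variants, almost every level set of a suitable level-set solution is a Brakke flow and a BV solution \cite{ES,UL,KLT}. Ilmanen \cite{Il} obtained a unit-density Euclidean flow for data which do not fatten. For general data, \cite{ST,Ta,DS} construct moving sets together with a Brakke flow, whose mass may however exceed the perimeter of the sets. Elliptic regularization has recently been developed for anisotropic flows, and related to level-set and Brakke flows, in \cite{ADMS}. Level-set solutions exist for all convex anisotropies \cite{CMNP}, but they may fatten. To the best of our knowledge, the existence of a BV solution to (\ref{flow}) from an arbitrary datum has remained open, even for smooth anisotropies.

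We solve this problem in Theorem \ref{main}. If $\{\varphi\le1\}$ is strictly convex, every bounded set of finite perimeter generates a global BV solution, which satisfies the energy inequality between any two times. The mobility may be $m=\varphi$ or, for uniformly convex $\varphi$, any $C^2$ mobility. The solutions form an order-preserving semigroup. For $\varphi$ of class $C^1$ they also satisfy Brakke's inequality.

Our starting point is the comparison argument of Melchionna \cite{Me} for equations with nonunique solutions. A WED functional $I_\e$, defined on entire trajectories, typically satisfies
\begin{equation}\label{lattice}
I_\e(u\vee v)+I_\e(u\wedge v)\le I_\e(u)+I_\e(v).
\end{equation}
Hence any two minimizers can be replaced by ordered ones, and the order survives as $\e\to0$. We use (\ref{lattice}) for a different purpose, namely to remove hidden energy.

As in \cite{Il}, hidden energy can be discarded at a given time by restarting the approximation from the limit set. Without uniqueness, however, a restart changes the future, and new hidden energy may appear. We therefore let the approximate solutions jump, and we assign to each jump a cost which, thanks to (\ref{lattice}), does not grow when one takes the supremum with another trajectory. It follows that among the limits of trajectories of vanishing cost there is a largest one. Restarting can only lower it. We continue to descend until we reach a trajectory which no restart changes, and along this trajectory the energies converge. The cost and the descent are the new ingredients. The WED functional for the perimeter is that of \cite{Il} (see \cite{ADMS} for anisotropic versions), and the use of its minimum value as a Lyapunov function follows \cite{RSSS}.

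Let us comment on the scope of the method. It uses no monotonicity formula, density estimate, regularity theory, or level-set formulation. This is why it reaches nonsmooth anisotropies, and also problems which are not geometric. On the other hand, it is not constructive, and it does not show that the unmodified approximations converge in energy. If $\{\varphi\le1\}$ has flat pieces, as in the crystalline case, we exclude hidden energy but not infinitesimal corrugations. In that case we prove only the varifold form of (\ref{flow}) given in Definition \ref{defcorr}.

The abstract result is stated and proved in Section \ref{secabs}. Section \ref{secmcf} applies it to (\ref{flow}), and Section \ref{secflame} to flame propagation. Standard facts on perimeters are collected in the appendix.

\section{Notation, assumptions, and main result}\label{secabs}

Let $\Omega\subset\R^d$ be bounded and open, and let $\|\cdot\|$ be the norm of $L^1(\Omega)$. Let $X\subset L^1(\Omega)$ be closed and stable under the pointwise maximum $\vee$ and minimum $\wedge$. We are given a functional $\Phi:X\to[0,\infty]$ with domain $D=\{\Phi<\infty\}$.

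For $\e\in\{1/n:n\in\mathbb N\}$ we are also given $\Phi_\e:X\to[0,\infty]$, with domain $D_\e$, and an \emph{order-preserving semigroup} $T_\e(t):D_\e\to D_\e$, $t\ge0$. This means that $T_\e(0)=\mathrm{id}$, that $T_\e(t+s)=T_\e(t)T_\e(s)$, and that $u\le v$ implies $T_\e(t)u\le T_\e(t)v$. No continuity in $t$ is required. We assume the following.

\begin{description}
\item[(A1)] $\Phi_\e(u\vee v)+\Phi_\e(u\wedge v)\le\Phi_\e(u)+\Phi_\e(v)$ for all $u,v\in X$.
\item[(A2)] $\Phi_\e\le\Phi$. If $\e_k\to0$ and $\sup_k\Phi_{\e_k}(u_k)<\infty$, then $(u_k)$ has a convergent subsequence. If $\e_k\to0$ and $u_k\to u$, then $\Phi(u)\le\liminf_k\Phi_{\e_k}(u_k)$.
\item[(A3)] There is $C>0$ such that, for all $\e$, $u\in D_\e$, and $t\ge0$,
\[
\|T_\e(t)u-u\|^2\le C\big(1+\Phi_\e(u)\big)(t+\e)\big(\Phi_\e(u)-\Phi_\e(T_\e(t)u)\big).
\]
\end{description}
By (A2) the sublevels of $\Phi$ are compact, and by (A3) $\Phi_\e$ does not increase along $T_\e$.

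\begin{definition}[Broken orbit]
For $a,b\in D_\e$ set
\begin{align*}
e_\e(a,b)&=\sup\{\Phi_\e(b)-\Phi_\e(x):x\in X,\ a\wedge b\le x\le a\vee b\},\\
c_\e(a,b)&=\sqrt\e+\|a-b\|+e_\e(a,b).
\end{align*}
A \emph{broken $\e$-orbit from} $u\in D$ consists of times $0=t_0<\dots<t_N<t_{N+1}=\infty$ and states $b_0,\dots,b_N\in D_\e$. We identify it with the curve $w(t)=T_\e(t-t_i)b_i$, $t\in[t_i,t_{i+1})$. The states before the jumps are $a_0=u$ and $a_i=T_\e(t_i-t_{i-1})b_{i-1}$, and
\[
\cost(w)=\sum_{i=0}^Nc_\e(a_i,b_i).
\]
\end{definition}

Note that $e_\e(a,b)\ge(\Phi_\e(b)-\Phi_\e(a))^+$ and $e_\e(a,a)=0$.

\begin{theorem}[Selection without hidden energy]\label{select}
Assume \emph{(A1)--(A3)}. Then there is an order-preserving semigroup $S_t:D\to D$ with continuous trajectories and with the following property. For every $u\in D$ there are $\e_k\to0$ and broken $\e_k$-orbits $w_k$ from $u$ such that $\cost(w_k)\to0$, $w_k(t)\to S_tu$ locally uniformly in $t\ge0$, and
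\begin{equation}\label{enconv}
\Phi_{\e_k}(w_k(t))\to\Phi(S_tu)\quad\text{for every }t\ge0 .
\end{equation}
\end{theorem}

\subsection{Preliminary results for the proof of Theorem \ref{select}}

Let $w$ be a broken $\e$-orbit from $u$ with cost $\delta\le1$, and put $L=\Phi(u)+1$. The jumps raise the energy by at most $\delta$ in total. Hence, for $s\le t$,
\begin{equation}\label{est1}
\Phi_\e(w(t))\le\Phi(u)+\delta,\qquad\Phi_\e(w(t))\le\Phi_\e(w(s))+\delta,
\end{equation}
and the energy drops along the unbroken pieces add up to at most $L$. Since $(N+1)\e\le\delta$, summing (A3) over the pieces with the Cauchy--Schwarz inequality gives
\begin{equation}\label{est2}
\|w(0)-u\|\le\delta,\qquad\|w(t)-w(s)\|\le\delta+C_L\sqrt{t-s+\delta},
\end{equation}
where $C_L^2=CL(1+L)$.

The next lemma extends the comparison argument of \cite{Me} to broken orbits.

\begin{lemma}[Comparison of broken orbits]\label{compare}
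Let $u\le u'$ belong to $D$, and let $w,w'$ be broken $\e$-orbits from $u,u'$. Then there is a broken $\e$-orbit $g$ from $u'$ with $g\ge w\vee w'$ and $\cost(g)\le\cost(w)+\cost(w')$.
\end{lemma}

\begin{proof}
Let $a,b,x\in D_\e$ with $x\ge a$. Then $a\wedge b\le x\wedge b\le b$, so (A1) yields
\begin{equation}\label{key}
\Phi_\e(x\vee b)-\Phi_\e(x)\le\Phi_\e(b)-\Phi_\e(x\wedge b)\le e_\e(a,b).
\end{equation}
Now let also $a',b',h\in D_\e$ with $h\ge a\vee a'$, and set $\tilde h=h\vee b\vee b'\in D_\e$. If $x\in D_\e$ and $h\le x\le\tilde h$, then $\tilde h=(x\vee b)\vee b'$. Two applications of (\ref{key}) thus give
\begin{equation}\label{key2}
e_\e(h,\tilde h)\le e_\e(a,b)+e_\e(a',b').
\end{equation}
Moreover $0\le\tilde h-h\le|b-a|+|b'-a'|$.

We let $g$ jump at every jump time of $w$ or $w'$, and define it inductively. At such a time let $a,a',h$ be the states of $w,w',g$ before the jump, and let $b,b'$ be those of $w,w'$ after it. If one of the two orbits does not jump, we take $b=a$ or $b'=a'$. Let $g$ jump from $h$ to $\tilde h$. The inequality $h\ge a\vee a'$ holds at time $0$. It propagates to the next jump time because $T_\e$ is an order-preserving semigroup. The bound on the cost follows from (\ref{key2}).
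\end{proof}

Fix a nonprincipal ultrafilter $\cU$ on the set of parameters $\e$. Its role is to make the limits from different data use the same subsequence. By (A2),
\begin{equation}\label{ultra}
\lim_\cU\Phi_\e(x_\e)<\infty\ \Longrightarrow\ x=\lim_\cU x_\e\text{ exists and }\Phi(x)\le\lim_\cU\Phi_\e(x_\e).
\end{equation}
Let $\rho$ be a bounded metric for locally uniform convergence of curves $[0,\infty)\to X$. For $u\in D$, let $\cS(u)$ be the set of curves $y$ for which there are broken $\e$-orbits $w_\e$ from $u$ with
\[
\lim_\cU\big(\cost(w_\e)+\rho(w_\e,y)\big)=0 .
\]
We say that $(w_\e)$ \emph{generates} $y$.

\begin{lemma}[Limits of broken orbits]\label{limits}
Let $u\in D$.
\begin{description}
\item[i)] $\cS(u)$ is nonempty and compact. Each $y\in\cS(u)$ is continuous and satisfies $y(0)=u$ and $\Phi(y(t))\le\Phi(u)$.
\item[ii)] Let $(w_\e)$ generate $y\in\cS(u)$, let $s>0$, and let $(w'_\e)$ generate $y'\in\cS(y(s))$. The curve equal to $y$ on $[0,s)$ and to $y'(\cdot-s)$ afterwards belongs to $\cS(u)$. It is generated by the same concatenation of $w_\e$ and $w'_\e$.
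\item[iii)] $\cS(u)$ has a largest element $t\mapsto\bar S_tu$. The maps $\bar S_t$ preserve order, and $\bar S_t\bar S_su\le\bar S_{t+s}u$.
\item[iv)] Let $\mathcal D\subset\cS(u)$ be nonempty and directed downwards. Then $\mathcal D$ has a lower bound in $\cS(u)$ which is the limit of a sequence in $\mathcal D$.
\end{description}
\end{lemma}

\begin{proof}
i) By (\ref{est1}), (\ref{est2}), and (\ref{ultra}), every family of broken orbits from $u$ whose cost vanishes along $\cU$ generates some $y$. This curve satisfies $y(0)=u$, $\Phi(y(t))\le\Phi(u)$, and
\begin{equation}\label{holder}
\|y(t)-y(s)\|\le C_L|t-s|^{1/2}.
\end{equation}
The orbits $T_\e(\cdot)u$ have cost $\sqrt\e$, so $\cS(u)\ne\emptyset$. The set $\cS(u)$ is closed, being the zero set of the $1$-Lipschitz function $y\mapsto\lim_\cU\inf_w(\cost(w)+\rho(w,y))$. Compactness follows from the Ascoli theorem.

ii) Only the new jump at time $s$ has to be estimated. It goes from a state $a_\e$ with $\|a_\e-w_\e(s)\|\le\cost(w_\e)$ to $b_\e=w'_\e(0)$. Along $\cU$ both states converge to $y(s)$, and $\lim_\cU\Phi_\e(b_\e)\le\Phi(y(s))$ by (\ref{est1}). Any $x_\e$ between $a_\e\wedge b_\e$ and $a_\e\vee b_\e$ converges to $y(s)$ as well. Hence $\lim_\cU\Phi_\e(x_\e)\ge\Phi(y(s))$ by (\ref{ultra}), and therefore $\lim_\cU c_\e(a_\e,b_\e)=0$.

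iii) Let $u\le u'$, $y\in\cS(u)$, and $y'\in\cS(u')$. By Lemma \ref{compare} and the proof of i),
\begin{equation}\label{dom}
\text{there is }g\in\cS(u')\text{ with }g\ge y\vee y'.
\end{equation}
The functional $\Lambda(y)=\int_0^\infty\ee^{-t}\int_\Omega y(t)\dd x\dd t$ is strictly increasing. By (\ref{holder}) it is continuous on $\cS(u)$, so it has a maximizer there. By (\ref{dom}) with $u'=u$, this maximizer is the largest element. Then (\ref{dom}) shows that $\bar S_t$ preserves order. The last inequality follows from ii) and maximality.

iv) Take a decreasing sequence $y_n\in\mathcal D$ with $\Lambda(y_n)\to\inf_{\mathcal D}\Lambda$. By compactness it converges to some $y\in\cS(u)$. For $y'\in\mathcal D$, directedness gives $\Lambda(y_n\wedge y')\ge\inf_{\mathcal D}\Lambda=\Lambda(y)$. Hence $\Lambda(y\wedge y')\ge\Lambda(y)$, that is, $y\le y'$.
\end{proof}

\subsection{Proof of Theorem \ref{select}}

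Call a family of maps $R_t:D\to D$, $t\ge0$, \emph{admissible} if each $R_t$ preserves order, $R_\cdot u\in\cS(u)$ for all $u\in D$, and
\begin{equation}\label{super}
R_tR_su\le R_{t+s}u\quad\text{for all }s,t\ge0,\ u\in D.
\end{equation}
We order admissible families pointwise. The family $\bar S$ is admissible by Lemma \ref{limits}.

Let $(R^\alpha)$ be a nonempty chain. Define $R_\cdot u\in\cS(u)$ by applying Lemma \ref{limits}.iv to $\{R^\alpha_\cdot u\}$. Then $R_tu$ is the infimum of the $R^\alpha_tu$, so $R_t$ preserves order. Moreover
\[
R_tR_su\le R^\alpha_tR^\alpha_su\le R^\alpha_{t+s}u\quad\text{for all }\alpha,
\]
which gives (\ref{super}). By Zorn's lemma there is a minimal admissible family $S$.

We claim that $S$ is a semigroup. For a finite set $\pi=\{0=t_0<\dots<t_n\}$ define
\[
S^\pi_t=S_{t-t_j}S_{t_j-t_{j-1}}\cdots S_{t_1-t_0},\qquad t_j=\max(\pi\cap[0,t]).
\]
By Lemma \ref{limits}.ii, $S^\pi_\cdot u\in\cS(u)$. By (\ref{super}) and order preservation, adding points to $\pi$ can only decrease $S^\pi$. Hence Lemma \ref{limits}.iv defines $\tilde S_\cdot u=\inf_\pi S^\pi_\cdot u\in\cS(u)$. The maps $\tilde S_t$ preserve order, and $\tilde S\le S$.

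Given $s,t$, and $\pi$, put $\pi'=\pi\cup\{s\}$ and $\pi''=\{r-s:r\in\pi',\ r\ge s\}$. Then
\[
\tilde S_t\tilde S_su\le S^{\pi''}_tS^{\pi'}_su=S^{\pi'}_{t+s}u\le S^\pi_{t+s}u .
\]
Taking the infimum over $\pi$ shows that $\tilde S$ is admissible. By minimality $\tilde S=S$. In particular $S_{t+s}\le S^{\{0,s\}}_{t+s}=S_tS_s$, which together with (\ref{super}) proves the claim.

Now fix $u\in D$ and let $y(t)=S_tu$. By the semigroup property, $y(s+\cdot)\in\cS(y(s))$ for every $s$. In particular $\Phi\circ y$ is nonincreasing. Choose increasing finite sets $\pi_k\ni0$ whose union $\Pi$ is dense in $[0,\infty)$ and contains every discontinuity point of $\Phi\circ y$.

For fixed $k$, concatenate families generating $y(s+\cdot)\in\cS(y(s))$, for $s\in\pi_k$, as in Lemma \ref{limits}.ii. The result generates $y$. By (\ref{est1}), its energy at each $s\in\pi_k$ has $\cU$-limit at most $\Phi(y(s))$. We can therefore pick $\e_k\le1/k$ and a broken $\e_k$-orbit $w_k$ from $u$ such that
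\[
\cost(w_k)+\rho(w_k,y)\le\frac1k,\qquad\Phi_{\e_k}(w_k(s))\le\Phi(y(s))+\frac1k\quad\text{for }s\in\pi_k .
\]
By (\ref{est1}) and the choice of $\Pi$, for every $t\ge0$,
\[
\limsup_k\Phi_{\e_k}(w_k(t))\le\inf_{s\in\Pi,\ s\le t}\Phi(y(s))=\Phi(y(t)).
\]
The reverse inequality for the lower limit is part of (A2). This proves Theorem \ref{select}.

\section{Application to anisotropic mean curvature flow}\label{secmcf}

Let $d\ge2$. We assume that $\varphi,m:\R^d\to[0,\infty)$ are positively $1$-homogeneous and positive away from the origin, and that
\begin{equation}\label{mob}
\varphi\text{ and }\varphi-c_0m\text{ are convex for some }c_0>0 .
\end{equation}
Neither function has to be even. Condition (\ref{mob}) holds for every convex $\varphi$ with $m=\varphi$. If $\varphi-c|\cdot|$ is convex for some $c>0$, it holds for every $m\in C^2(\R^d\setminus\{0\})$, in particular for $m=|\cdot|$.

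Consider a family $(E_t)_{t\ge0}$ of uniformly bounded sets, continuous in $L^1$, with $\sup_tP_\varphi(E_t)<\infty$. We write $\chi(x,t)=\chi_{E_t}(x)$ and $\lambda=(\Ha^{d-1}\llcorner\partial^*E_t)\otimes\mathrm dt$. The operators $\nabla$, $\dv$, and $D$ act on $x$ unless stated otherwise.

\begin{definition}[BV solution]
The family $(E_t)$ is a \emph{BV solution} to \emph{(\ref{flow})} if there are $V\in L^2(\lambda)$ and $z\in L^\infty(\lambda;\R^d)$, with $z\in\partial\varphi(\nu)$ $\lambda$-a.e., such that
\begin{gather}
\partial_t\chi=V\lambda\quad\text{in }\mathcal D'(\R^d\times(0,\infty)),\label{bv1}\\
\int\Big(\varphi(\nu)\dv\xi-\nu\cdot D\xi\,z+\frac{V}{m(\nu)}\,\xi\cdot\nu\Big)\dd\lambda=0,\label{bv2}\\
P_\varphi(E_t)+\int_{\R^d\times(s,t)}\frac{V^2}{m(\nu)}\dd\lambda\le P_\varphi(E_s)\label{bv3}
\end{gather}
for all $\xi\in C^1_c(\R^d\times(0,\infty);\R^d)$ and all $0\le s<t$.
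\end{definition}

If $\{\varphi\le1\}$ has flat pieces, a surface can be corrugated without changing its energy. As is customary for crystalline problems \cite{Tay}, we describe corrugations by varifolds.

\begin{definition}[Corrugated BV solution]\label{defcorr}
The family $(E_t)$ is a \emph{corrugated BV solution} if the following holds. There is a measure $\gamma=\gamma_{x,t}\otimes\lambda$, where the $\gamma_{x,t}$ are positive measures on $\mathbb S^{d-1}$ satisfying
\begin{equation}\label{corr}
\int\theta\dd\gamma_{x,t}(\theta)=\nu,\qquad\int\varphi(\theta)\dd\gamma_{x,t}(\theta)=\varphi(\nu)\qquad\lambda\text{-a.e.}
\end{equation}
There are $v\in L^2(\gamma)$ and $z(x,t,\theta)\in\partial\varphi(\theta)$ such that \emph{(\ref{bv1})} holds with $V=\int v\dd\gamma_{x,t}$, and \emph{(\ref{bv2})--(\ref{bv3})} hold with $(\gamma,\theta,v)$ in place of $(\lambda,\nu,V)$.
\end{definition}

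\begin{theorem}[Anisotropic mean curvature flow]\label{main}
Assume \emph{(\ref{mob})} and let $Q\subset\R^d$ be an open cube. There is an order-preserving semigroup $S_t$ on the subsets of $Q$ with finite perimeter in $\R^d$ such that every trajectory $E_t=S_tE_0$ has the following properties.
\begin{description}
\item[i)] It is a corrugated BV solution.
\item[ii)] If $\{\varphi\le1\}$ is strictly convex, it is a BV solution.
\item[iii)] If in addition $\varphi\in C^1(\R^d\setminus\{0\})$, then for all $0\le s<t$ and all $0\le\psi\in C^1_c(\R^d)$ it satisfies Brakke's inequality
\[
P^\psi_\varphi(E_t)-P^\psi_\varphi(E_s)\le\int_{\R^d\times(s,t)}\Big(V\,\nabla\varphi(\nu)\cdot\nabla\psi-\psi\,\frac{V^2}{m(\nu)}\Big)\dd\lambda,
\]
where $P^\psi_\varphi(E)=\int_{\partial^*E}\psi\,\varphi(\nu)\dd\Ha^{d-1}$.
\end{description}
\end{theorem}

Every bounded set lies in some cube, so the datum is arbitrary. Part ii) covers, for instance, $\varphi(p)=|p|+\sum_i|p_i|$, whose Wulff shape has flat facets.

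\subsection{Preliminary results for the proof of Theorem \ref{main}}

Decreasing $c_0$ preserves (\ref{mob}), and multiplying $m$ by a constant amounts to rescaling time. We may thus assume that $\varphi_0=\varphi-m$ is convex and nonnegative. For $(p,q)\in\R^d\times\R$ set
\[
G=\sqrt{m(p)^2+\e q^2},\qquad F=\varphi_0(p)+G\ge\varphi(p).
\]
The function $F$ is convex. Indeed, it is the supremum of the convex functions $(1-\alpha)\varphi_0(p)+\alpha\varphi(p)+\beta\sqrt\e\,q$ over $\alpha\ge0$, $\alpha^2+\beta^2\le1$. Denote one-sided directional derivatives by a prime. For $(p,q)\ne0$ we have $F'((p,q);(h,h_0))=\Gamma(h)+\e qh_0/G$, where
\begin{equation}\label{Gamma}
\Gamma(h)=\frac mG\,\varphi'(p;h)+\Big(1-\frac mG\Big)\varphi_0'(p;h),\qquad m=m(p).
\end{equation}

Let $X$ be the family of measurable subsets of $\Omega=Q$, identified with their characteristic functions, and let $\Phi=P_\varphi$. A \emph{competitor} is a set $\bA\subset\R^d\times(0,\infty)$, bounded in $x$, with finite perimeter in $\R^d\times(0,T)$ for every $T$. We denote by $A_t$ its left trace at time $t>0$, and by $A_{0+}$ its trace at time $0$.

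Given a datum $A\in X$, we put $A_0=A$ and define a vector measure $\sigma$ on $\R^d\times[0,\infty)$ by
\[
\sigma=-D_{x,t}\chi_\bA\ \text{ on }\{t>0\},\qquad\sigma=\big(0,(\chi_A-\chi_{A_{0+}})\dd x\big)\ \text{ on }\{t=0\}.
\]
Write $\sigma=(p,q)|\sigma|$. For $J\subset[0,\infty)$, the symbol $\int_Jf$ without a differential stands for $\int_{\R^d\times J}f\dd|\sigma|$, and $J$ is omitted if $J=[0,\infty)$. The WED functional and its minimum value are
\[
I_\e(\bA,A)=\frac1\e\int\ee^{-t/\e}F,\qquad\Phi_\e(A)=\inf_\bA I_\e(\bA,A).
\]
The empty competitor shows that $\Phi_\e(A)<\infty$, and the cylinder $A\times(0,\infty)$ shows that $\Phi_\e(A)\le P_\varphi(A)$.

\begin{lemma}[WED minimizers]\label{wed}
For each $A\in X$ the functional $I_\e(\cdot,A)$ has a smallest minimizer $\bA$, and $\bA\subset Q\times(0,\infty)$. The maps $T_\e(t)A=A_t$ form an order-preserving semigroup, \emph{(A1)} holds, and
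\begin{equation}\label{dpp}
\Phi_\e(A_s)=\frac1\e\int_{[s,\infty)}\ee^{-(t-s)/\e}F\quad\text{for all }s\ge0.
\end{equation}
\end{lemma}

\begin{proof}
The functional $I_\e(\cdot,A)$ is lower semicontinuous and does not increase under intersection with $Q\times\R$. Moreover
\begin{equation}\label{sub}
I_\e(\bA\cup\bB,A\cup B)+I_\e(\bA\cap\bB,A\cap B)\le I_\e(\bA,A)+I_\e(\bB,B).
\end{equation}
These facts are justified in the appendix. Minimizers contained in $Q\times(0,\infty)$ thus exist and form a compact set in $L^1_{\rm loc}$, and (A1) follows from (\ref{sub}).

We now argue as in \cite{Me}. Let $A\subset B$, and let $\bA,\bB$ be corresponding minimizers. Since $I_\e(\bA\cup\bB,B)\ge I_\e(\bB,B)$, (\ref{sub}) shows that $\bA\cap\bB$ is a minimizer for $A$. Taking $A=B$, we see that a minimizer with least $\int_\bA\ee^{-t}\dd x\dd t$ is contained in every other one. Taking $A\subset B$, we see that smallest minimizers are ordered.

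Let $\bA^s$ be the part of $\bA$ above time $s$, translated back to time $0$. Then
\[
I_\e(\bA,A)=\frac1\e\int_{[0,s)}\ee^{-t/\e}F+\ee^{-s/\e}I_\e(\bA^s,A_s).
\]
The same formula holds when $\bA^s$ is replaced by any other competitor and the two parts are glued. Hence $\bA^s$ is the smallest minimizer for $A_s$. This gives the semigroup property and (\ref{dpp}).
\end{proof}

From now on $\bA$ denotes the smallest minimizer and $\sigma$ its measure.

\begin{lemma}[Inner variations]\label{inner}
For all vector fields $\xi$ and functions $\zeta$ of class $C^1_c(\R^d\times(0,\infty))$,
\begin{align}
\int\Big(F\dv\xi+\Gamma(-D\xi^Tp)-\frac qG\,(\xi+\e\partial_t\xi)\cdot p\Big)&\ge0,\label{space}\\
\int\Big(F\partial_t\zeta+\Gamma(-q\nabla\zeta)-\frac{q^2}G\,(\zeta+\e\partial_t\zeta)\Big)&\ge0.\label{time}
\end{align}
Moreover, for $0\le s<t$ and Borel sets $J\subset[0,\infty)$,
\begin{equation}\label{energy}
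\Phi_\e(A_s)-\Phi_\e(A_t)=\int_{[s,t)}\frac{q^2}G,\qquad\int_JF=\int_J\Phi_\e(A_\tau)\dd\tau+\e\int_J\frac{q^2}G .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y\in C^1_c(\R^d\times(0,\infty);\R^{d+1})$ have time component $Y_0$, and deform $\bA$ by $\mathrm{id}+\tau Y$. With $n=(p,q)$ and space-time derivatives,
\[
\cof(\mathrm{Id}+\tau DY)\,n=n+\tau\big((\dv Y)n-DY^Tn\big)+O(\tau^2).
\]
By (\ref{change}) and minimality, the right derivative at $\tau=0$ gives
\[
\int\ee^{-t/\e}\Big(F\,\big(\dv Y-Y_0/\e\big)+F'(n;-DY^Tn)\Big)\ge0 .
\]
The choices $Y=\ee^{t/\e}(\xi,0)$ and $Y=\ee^{t/\e}(0,\zeta)$ yield (\ref{space}) and (\ref{time}).

Let $f$ and $r$ be the time marginals of $F|\sigma|$ and $(q^2/G)|\sigma|$. Then $g=f-\e r$ is the time marginal of $(\varphi_0+m^2/G)|\sigma|$. Hence $0\le g\le f$, and $g(\{0\})=0$ because $p=0$ at $t=0$. Since $\bA$ is bounded in $x$, we may use (\ref{time}) with $\pm\zeta(t)$. This gives $g'=-r$ in $\mathcal D'(0,\infty)$.

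Put $W(s)=\Phi_\e(A_s)$. By (\ref{dpp}),
\begin{equation}\label{ode}
\e\big(W(t)-W(s)\big)=\int_s^tW\dd\tau-f([s,t)).
\end{equation}
Thus $\e(W-g)'=W-g$, and $W-g=c\,\ee^{t/\e}$ on $(0,\infty)$ for some constant $c$. As $\ee^{-t/\e}W(t)\to0$ and $\int\ee^{-t/\e}\dd g<\infty$, we have $c=0$. Therefore $f=W\dd t+\e r$. This is the second identity in (\ref{energy}), and inserting it in (\ref{ode}) gives the first.
\end{proof}

By (\ref{energy}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{A3}
|A_t\triangle A|^2\le\Big(\int_{[0,t)}|q|\Big)^2\le(t+\e)\,\Phi_\e(A)\big(\Phi_\e(A)-\Phi_\e(A_t)\big).
\end{equation}
This is (A3). To check (A2), let $\psi\in C^1(\R^d)$ with $0\le\psi\le1$, and define the localized energy
\[
\Phi^\psi_\e(A)=\frac1\e\int\ee^{-t/\e}\psi F\ \ge\ \int_0^\infty\ee^{-\tau}P^\psi_\varphi(A_{\e\tau})\dd\tau .
\]
Taking $\psi=1$, we find $\tau\in(0,1)$ with $P_\varphi(A_{\e\tau})\le2\Phi_\e(A)$. Together with (\ref{A3}), this gives the compactness in (A2). If $\e_k\to0$ and $A^k\to A$ with $\Phi_{\e_k}(A^k)$ bounded, then $A^k_{\e_k\tau}\to A$ for each $\tau$ by (\ref{A3}). Fatou's lemma yields
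\begin{equation}\label{liminf}
P^\psi_\varphi(A)\le\liminf_k\Phi^\psi_{\e_k}(A^k).
\end{equation}
Hence (A1)--(A3) hold. The next lemma is needed only for Brakke's inequality.

\begin{lemma}[Localized energy]\label{local}
Let $\psi\in C^1_c(\R^d)$ with $0\le\psi\le1$, and let $\Phi_\e(A),\Phi_\e(B)\le L$. Then, for $s>0$ and with $C=C(\varphi,m,\psi,L)$,
\begin{align}
\Phi^\psi_\e(A_s)&\le\Phi^\psi_\e(A)+\int_{[0,s)}\Big(\Gamma(-q\nabla\psi)-\psi\frac{q^2}G\Big)+C\sqrt\e,\label{loc1}\\
\Phi^\psi_\e(B)&\le\Phi^\psi_\e(A)+C\,c_\e(A,B).\label{loc2}
\end{align}
\end{lemma}

\begin{proof}
Let $\eta=\chi_{[0,s)}-\ee^{-t/\e}+\chi_{[s,\infty)}\ee^{-(t-s)/\e}$. This function is Lipschitz and nonnegative, decays like $\ee^{-t/\e}$, and satisfies $\eta(0)=0$ and $\eta+\e\eta'=\chi_{[0,s)}$. In (\ref{time}), $\partial_t\zeta$ is integrated against $(F-\e q^2/G)|\sigma|$, whose time marginal is absolutely continuous by (\ref{energy}). By approximation we may therefore take $\zeta=\psi\eta$, with $\eta'$ the right derivative. We obtain
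\[
\Phi^\psi_\e(A)-\Phi^\psi_\e(A_s)+\int\eta\,\Gamma(-q\nabla\psi)-\int_{[0,s)}\psi\frac{q^2}G\ge0 .
\]
Since $|q|\le F/\sqrt\e$, (\ref{dpp}) gives $\int|\eta-\chi_{[0,s)}|\,|q|\le2L\sqrt\e$. This proves (\ref{loc1}).

For (\ref{loc2}), put $u=\psi\chi_\bA+(1-\psi)\chi_\bB$ and $u_0=\psi\chi_A+(1-\psi)\chi_B$. For $\ell\in(0,1)$ the set $\{u_0>\ell\}$ lies between $A\cap B$ and $A\cup B$. Hence
\[
\Phi_\e(B)-e_\e(A,B)\le\Phi_\e(\{u_0>\ell\})\le I_\e(\{u>\ell\},\{u_0>\ell\})
\]
for a.e.\ $\ell$. Integrate in $\ell$, and use the coarea formula, the product rule, and the subadditivity of $F$. This gives
\[
\Phi_\e(B)-e_\e(A,B)\le\Phi^\psi_\e(A)+\Phi_\e(B)-\Phi^\psi_\e(B)+\frac C\e\int_0^\infty\ee^{-t/\e}|A_t\triangle B_t|\dd t .
\]
By (\ref{A3}), the last term is at most $C(|A\triangle B|+\sqrt\e)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $S_t$ be the semigroup of Theorem \ref{select}. Fix $E_0$, put $E_t=S_tE_0$ and $L=P_\varphi(E_0)+1$, and let $w_k$ be the corresponding broken orbits, with costs $\delta_k\to0$, $\delta_k\le1$.

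\medskip\noindent\emph{Step 1: estimates.} On each interval $[t_i,t_{i+1})$ of $w_k$, let $\sigma_k=(p,q)|\sigma_k|$ be the time translate of the measure of the smallest minimizer with datum $b_i$. Integrals without a differential now refer to $|\sigma_k|$, and $\e=\e_k$. Summing (\ref{energy}) over the pieces gives
\begin{gather}
\int_{[s,t)}\frac{q^2}G\le\Phi_\e(w_k(s))-\Phi_\e(w_k(t))+\delta_k,\qquad\int\frac{q^2}G\le L,\label{b1}\\
0\le\int_JF-\int_J\Phi_\e(w_k(\tau))\dd\tau\le L\e .\label{b2}
\end{gather}
We have $F-\varphi(p)=G-m\le\e q^2/G$. By the Cauchy--Schwarz inequality it follows that
\begin{gather}
\int_JF\le L(|J|+\e),\qquad\int_J|q|\le L\sqrt{|J|+\e},\label{b3}\\
\int(G-m)\le L\e,\qquad\int\Big(1-\frac mG\Big)|q|\le L\sqrt\e .\label{b4}
\end{gather}
Let $\chi_k(\cdot,t)=\chi_{w_k(t)}$. On $\{t>0\}$ we have $p|\sigma_k|=-D\chi_k$. The measure $\partial_t\chi_k+q|\sigma_k|$ comes only from the jumps of $w_k$, so its total variation is at most $\delta_k$.

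\medskip\noindent\emph{Step 2: the limit varifold.} Let $\gamma_k$ be the image of $|p||\sigma_k|$ under $(x,t)\mapsto(x,t,\theta)$, where $\theta=p/|p|$. Put $v_k=-q\,m(p)/(|p|G)$. Then
\begin{equation}\label{vk}
\frac{v_k^2}{m(\theta)}\,|p|\le\frac{q^2}G,\qquad v_k|p|=-\frac mG\,q,\qquad\frac{v_k}{m(\theta)}\,\theta\,|p|=-\frac qG\,p .
\end{equation}
By (\ref{b1}), (\ref{b3}), and the appendix, along a subsequence $\gamma_k\rightharpoonup\gamma$ and $v_k\gamma_k\rightharpoonup v\gamma$, with $v\in L^2(\gamma)$. Lower semicontinuity, (\ref{b1}), and (\ref{enconv}) give the energy inequality (\ref{bv3}) for $(\gamma,\theta,v)$.

The $(x,t)$-marginal of $\theta\gamma$ is $-D\chi=\nu\lambda$. By Jensen's inequality, the $(x,t)$-marginal of $\varphi(\theta)\gamma$ is at least $\varphi(\nu)\lambda$. On the other hand, by (\ref{b2}), (\ref{b4}), and (\ref{enconv}), its time marginal is $P_\varphi(E_t)\dd t$. This is also the time marginal of $\varphi(\nu)\lambda$, so the two measures coincide. Since $\varphi>0$ on the sphere, we get $\gamma=\gamma_{x,t}\otimes\lambda$ and (\ref{corr}).

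By Step 1, (\ref{b4}), and (\ref{vk}), the $(x,t)$-marginal of $v\gamma$ is $\partial_t\chi$. This is (\ref{bv1}).

\medskip\noindent\emph{Step 3: the motion law.} Let $J_k$ be the $\e_k$-neighbourhood of the jump times of $w_k$, so that $|J_k|\le2\delta_k$. Choose a smooth $\eta_k(t)\in[0,1]$ which vanishes near the jump times, equals $1$ outside $J_k$, and satisfies $\e_k|\eta_k'|\le C$. Given $\xi$, apply (\ref{space}) to $\eta_k\xi$ on each piece, and sum.

We have $|p|\le CG$. Hence the contribution of $J_k$ is bounded by $C\int_{J_k}(F+|q|)$, which tends to $0$ by (\ref{b3}). So does the term containing $\e\partial_t\xi$. By (\ref{Gamma}) and (\ref{b4}), we may replace $F$ by $\varphi(p)$ and $\Gamma$ by $\varphi'(p;\cdot)$, with vanishing error. Using (\ref{vk}), we find
\[
\liminf_k\int\Big(\varphi(\theta)\dv\xi+\varphi'(\theta;-D\xi^T\theta)+\frac{v_k}{m(\theta)}\,\xi\cdot\theta\Big)\dd\gamma_k\ge0 .
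\]
The directional derivative of a convex function is upper semicontinuous in both arguments. Therefore
\begin{equation}\label{ineq}
\int\Big(\varphi(\theta)\dv\xi+\varphi'(\theta;-D\xi^T\theta)+\frac v{m(\theta)}\,\xi\cdot\theta\Big)\dd\gamma\ge0\quad\text{for all }\xi .
\end{equation}

Let $Z$ be the set of $z\in L^\infty(\gamma;\R^d)$ with $z\in\partial\varphi(\theta)$ a.e. It is convex and weakly$^*$ compact. For $z\in Z$, let $\ell_z(\xi)$ be the left-hand side of (\ref{bv2}) written for $(\gamma,\theta,v)$. Then $\{\ell_z:z\in Z\}$ is a convex, weakly$^*$ compact set of linear functionals. By measurable selection, $\max_z\ell_z(\xi)$ is the left-hand side of (\ref{ineq}). If no $\ell_z$ vanished identically, the Hahn--Banach theorem would give $\xi$ with $\max_z\ell_z(\xi)<0$, contradicting (\ref{ineq}). This proves i).

If $\{\varphi\le1\}$ is strictly convex, the equality in Jensen's inequality expressed by (\ref{corr}) forces $\gamma_{x,t}=\delta_\nu$. This proves ii).

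\medskip\noindent\emph{Step 4: Brakke's inequality.} We may assume that $0\le\psi\le1$. Apply (\ref{loc1}) to each piece and (\ref{loc2}) to each jump. Every jump costs at least $\sqrt\e$, so
\begin{equation}\label{br}
\Phi^\psi_\e(w_k(t))-\Phi^\psi_\e(w_k(s))\le\int_{[s,t)}\Big(\Gamma(-q\nabla\psi)-\psi\frac{q^2}G\Big)+C\delta_k .
\end{equation}
By (\ref{liminf}) for $\psi$ and for $1-\psi$, and by (\ref{enconv}), we have $\Phi^\psi_{\e_k}(w_k(\tau))\to P^\psi_\varphi(E_\tau)$ for every $\tau$. By (\ref{Gamma}), (\ref{b4}), and (\ref{vk}), the right-hand side of (\ref{br}) is at most
\[
\int_{\{s\le\tau<t\}}\Big(v_k\nabla\varphi(\theta)\cdot\nabla\psi-\psi\frac{v_k^2}{m(\theta)}\Big)\dd\gamma_k+o(1).
\]
The integral of the first term converges, because $\nabla\varphi$ is continuous and, by (\ref{b3}), $|v_k|\gamma_k$ does not concentrate at the times $s$ and $t$. The integral of $\psi v_k^2/m(\theta)$ is lower semicontinuous. As $\gamma_{x,t}=\delta_\nu$, we obtain iii). The proof of Theorem \ref{main} is complete.

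\section{One more example: flame propagation}\label{secflame}

Let $\Omega$ be bounded and open. We consider the problem of Caffarelli and V\'azquez \cite{CV},
\[
u_t=\Delta u\ \text{ in }\{u>0\},\qquad|\nabla u|=1\ \text{ on }\Omega\cap\partial\{u>0\},
\]
with $u\ge0$ and $u=0$ on $\partial\Omega$. Its energy and the standard regularization are
\[
\Phi(u)=\int_\Omega\big(|\nabla u|^2+\chi_{\{u>0\}}\big)\dd x,\qquad\Phi_\e(u)=\int_\Omega\big(|\nabla u|^2+B(u/\e)\big)\dd x,
\]
both equal to $\infty$ outside $H^1_0(\Omega)$. Here $B$ is smooth and nondecreasing, with $B=0$ on $(-\infty,0]$ and $B=1$ on $[1,\infty)$.

Limits of the regularized flows satisfy a domain-variation identity in which an additional unknown function, possibly larger than $\chi_{\{u>0\}}$, takes the place of $\chi_{\{u>0\}}$; see Weiss \cite{We}. Theorem \ref{select} removes this unknown.

\begin{theorem}[Flame propagation]
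For every $0\le u_0\in H^1_0(\Omega)$ there is $0\le u\in L^\infty(0,\infty;H^1_0(\Omega))$, with $u_t\in L^2(\Omega\times(0,\infty))$ and $u(0)=u_0$, such that
\begin{gather}
\iint\big(u_t\,u\zeta+\nabla u\cdot\nabla(u\zeta)\big)\dd x\dd t=0,\label{fl1}\\
\iint\Big(\big(|\nabla u|^2+\chi_{\{u>0\}}\big)\dv\xi-2\nabla u\cdot D\xi\nabla u-2u_t\,\xi\cdot\nabla u\Big)\dd x\dd t=0,\label{fl2}\\
\Phi(u(t))+2\int_s^t\!\!\int_\Omega u_t^2\dd x\dd\tau\le\Phi(u(s))\label{fl3}
\end{gather}
for all functions $\zeta$ and vector fields $\xi$ of class $C^1_c(\Omega\times(0,\infty))$ and all $0\le s<t$. These solutions can be chosen to form an order-preserving semigroup.
\end{theorem}

Inequality (\ref{fl3}) is an essential part of the statement. It prevents the zero set of $u_0$ from being filled instantly, as it would be by the heat flow.

\medskip
\begin{proof}
Let $X=\{u\in L^1(\Omega):u\ge0\}$, and let $T_\e$ be the semigroup of
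\begin{equation}\label{semi}
2u_t=2\Delta u-\e^{-1}B'(u/\e)
\end{equation}
with zero boundary values. It preserves order and nonnegativity, and $\Phi_\e$ decreases along it at the rate $2\int u_t^2\dd x$. This gives (A3). Condition (A1) holds with equality, and (A2) follows from Rellich's theorem and Fatou's lemma.

Let $u(t)=S_tu_0$ and $w_k$ be given by Theorem \ref{select}. Each of the two terms of the energy satisfies the lower bound in (A2) separately. Hence (\ref{enconv}) implies that, for every $t$,
\[
w_k(t)\to u(t)\text{ in }H^1_0(\Omega),\qquad B(w_k(t)/\e_k)\to\chi_{\{u(t)>0\}}\text{ in }L^1(\Omega).
\]
The time derivatives of $w_k$ on the unbroken pieces are bounded in $L^2(\Omega\times(0,\infty))$. They converge weakly to $u_t$, since the total size of the jumps tends to $0$. The energy identity on the pieces and (\ref{enconv}) then give (\ref{fl3}).

At almost every time, multiply (\ref{semi}) by $\zeta(w_k-\e_k)^+$ and by $\xi\cdot\nabla w_k$, and integrate by parts in space. In the first case the reaction term drops out. Integrating in time and letting $k\to\infty$ gives (\ref{fl1}) and (\ref{fl2}).
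\end{proof}

\section{Appendix, anisotropic perimeters}

Let $F:\R^n\to[0,\infty)$ be convex and positively $1$-homogeneous, and let $\omega\ge0$ be continuous on an open set $U\subset\R^n$. For $u\in BV_{\rm loc}(U)$ put $\mathcal P(u)=\int_U\omega\,F(-Du)$. We use the following standard facts \cite{AFP,Ma}.

\begin{enumerate}
\item $\mathcal P$ is subadditive and lower semicontinuous under local weak$^*$ convergence in $BV$.
\item The coarea formula $\mathcal P(u)=\int_\R\mathcal P(\chi_{\{u>\ell\}})\dd\ell$ holds. Applied to $\chi_A+\chi_B$, it gives $\mathcal P(\chi_{A\cup B})+\mathcal P(\chi_{A\cap B})\le\mathcal P(\chi_A)+\mathcal P(\chi_B)$.
\item If $\Psi$ is an orientation-preserving $C^1$ diffeomorphism of $U$, then
\begin{equation}\label{change}
\mathcal P(\chi_{\Psi(A)})=\int_{\partial^*A}(\omega\circ\Psi)\,F(\cof D\Psi\,\nu)\dd\Ha^{n-1}.
\end{equation}
\item Let $\gamma_k\rightharpoonup\gamma$ be positive Radon measures with $\sup_k\int v_k^2\dd\gamma_k<\infty$. Along a subsequence, $v_k\gamma_k\rightharpoonup v\gamma$ for some $v\in L^2(\gamma)$. Moreover $\int\omega v^2\dd\gamma\le\liminf_k\int\omega v_k^2\dd\gamma_k$ for every lower semicontinuous $\omega\ge0$.
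\end{enumerate}

We finally justify the properties of $I_\e$ used in Lemma \ref{wed}. It is the sum of a functional of type $\mathcal P$ on $\{t>0\}$ and of the boundary term $\e^{-1/2}|A_{0+}\triangle A|$. Both terms satisfy (\ref{sub}).

If $A$ has finite perimeter, then $I_\e(\bA,A)$ differs by a constant from the weighted perimeter of $\bA\cup(A\times(-\infty,0])$ in $\{t>-1\}$. Hence it is lower semicontinuous in $\bA$. The general case follows by approximation, because $|I_\e(\bA,A)-I_\e(\bA,A')|\le\e^{-1/2}|A\triangle A'|$.

Let $H\supset Q$ be a half-space with outer normal $\nu_H$, and let $z\in\partial\varphi(\nu_H)$. The field $\ee^{-t/\e}(z,0)$ is divergence free and has no flux through $\{t=0\}$. Moreover $z\cdot p\le F(p,q)$, with equality at $(p,q)=(\nu_H,0)$. By the divergence theorem on $\bA\setminus(H\times\R)$, intersecting $\bA$ with $H\times\R$ does not increase the weighted perimeter. It does not increase the boundary term either, since $A\subset H$. As $Q$ is a finite intersection of half-spaces, the same holds for $Q\times\R$.

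\end{document}
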